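\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\newcommand{\sS}{\mathsf S}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\osc}{osc}

\title{Chaotic directions for tight-binding Fermi surfaces have measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study plane sections of the level surfaces of $\cos x+\cos y+\cos z$, and of a class of analytic triply periodic functions that contains all $A\cos x+B\cos y+C\cos z$. For every function in this class we prove the conjecture of Novikov and Maltsev that the directions of chaotic sections form a set of measure zero. No genericity is assumed. One such function determines only a hypersurface in the space of symmetric systems of isometries of order three. The main step is to show that the infinitely renormalizable systems form a null set on every analytic hypersurface of this kind.
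\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical background and main result}
Let $f$ be a triply periodic function on $\R^3$. In the theory of metals $f$ is a dispersion law and its level surfaces are Fermi surfaces. An electron in a magnetic field $H$ moves along the intersection of a level surface with a plane orthogonal to $H$. S.~P.~Novikov \cite{N} asked how these curves behave at infinity. A.~Zorich \cite{Z} and I.~Dynnikov \cite{D1} showed that as a rule each of them stays in a straight strip, and S.~Tsarev and Dynnikov found exceptions. We call the direction of $H$ \emph{chaotic} for $f$ if, for some level and some plane orthogonal to $H$, the section has a connected component that lies in no strip.

Novikov and A.~Maltsev conjectured that the chaotic directions have measure zero, and even Hausdorff dimension less than two (see \cite{MN,DN,DMN}). The standard test case is $\cos x+\cos y+\cos z$, the tight-binding law of the simple cubic lattice. The computations of R.~De Leo \cite{DL} show a fractal set of chaotic directions for it.

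Rigorous results have come from linear families that are invariant under renormalization. De Leo and Dynnikov \cite{DD} proved that the measure is zero for the polyhedron $\{4,6\,|\,4\}$, whose chaotic directions are described by the Rauzy gasket. A.~Avila, P.~Hubert and A.~Skripchenko proved that this gasket has dimension less than two \cite{AHS1}, and estimated the diffusion rate of its sections \cite{AHS2}. Dynnikov, Hubert, P.~Mercat, O.~Paris-Romaskevich and Skripchenko \cite{DHMPS} showed that chaotic regimes have zero volume in the whole parameter space of centrally symmetric surfaces of genus three.

A given smooth function sweeps out only a curved hypersurface in that space. This hypersurface has zero volume and is not preserved by renormalization, so the results above give no information about it. As far as we know, the conjecture has not been established for $\cos x+\cos y+\cos z$, nor for any other explicit smooth function that has chaotic directions.

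\begin{definition}
A real analytic function $f$ on $\R^3$ is \emph{admissible} if it is even and $2$-periodic in each variable, strictly decreasing in each variable on $[0,1]^3$, and for every $E$ with
\begin{equation}\label{range}
\max_{i\ne j}f(\be_i+\be_j)<E<\min_i f(\be_i)
\end{equation}
the three \emph{necks} $\Sigma_i=\{\bx\in[-1,1]^3:\ x_i=1,\ f(\bx)\ge E\}$ are convex.
\end{definition}

\begin{theorem}\label{main}
For every admissible function the set of chaotic directions has Lebesgue measure zero. In particular, for all $A,B,C>0$ and almost every $H$, every component of every section orthogonal to $H$ of every surface
$$A\cos x+B\cos y+C\cos z=E$$
lies in a strip of finite width.
\end{theorem}

The theorem follows from a statement about symmetric systems of isometries (Theorem \ref{slice}). Their space has one parameter that records the position of the saddles. We let this parameter be an \emph{arbitrary} analytic function of the others, and prove that renormalization still terminates almost everywhere.

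The difficulty is that renormalization can make the hypersurface almost tangent to a face of the parameter cone, so that small lengths appear with conditional probability one. We use the fact that a hypersurface imposes only one relation. If that relation forces one length to be small, the other three are free.

\begin{remark}
We do not prove the dimension part of the conjecture, and we do not treat surfaces of genus greater than three. Theorem \ref{slice} applies to any analytic family of symmetric systems, but we carry out the geometric reduction only for admissible functions.
\end{remark}

\subsection{Organization of the paper}
In Section \ref{s2} we attach a system of four reflections to each level of an admissible function. In Section \ref{s3} we describe an induction on these systems and state Theorem \ref{slice}. In Section \ref{s4} we determine which hypersurfaces can avoid the holes of the induction. In Section \ref{s5} we construct balls adapted to the induction and prove a covering lemma. In Section \ref{s6} we prove both theorems.

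\subsection{Credits}
The passage from plane sections to systems of isometries, and the Rauzy induction for them, are due to Dynnikov \cite{D2}. Symmetric systems of order three were studied by Skripchenko \cite{S}, and a win--lose induction for this family appears in \cite{DHMPS}. Ours is a variant, derived below. The idea of returning to balanced lengths with definite probability goes back to S.~Kerckhoff \cite{K}. Non-divergence along submanifolds was developed in other settings in \cite{KM,MW}.

\section{Novikov's problem and systems of isometries}\label{s2}
Throughout, $H=(h_1,h_2,h_3)$ has positive and rationally independent coordinates. Since $f$ is even in each variable, this discards only a null set. The \emph{height} of a point $\bx$ is $H\cdot\bx$.

\subsection{Symmetric systems}
A \emph{system} is a segment $D\subset\R$ with four reflections, each acting on a subsegment that it preserves. Each reflection is marked by a point $O\in\Z^3$ whose height is its centre. A \emph{path} is a word in the reflections that can be applied to some point of $D$. Replacing each letter by the symmetry $\bx\mapsto 2O-\bx$ turns a path into an isometry $\gamma$ of $\R^3$. We call $\gamma^{-1}(0)$ the \emph{displacement} of the path.

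\begin{definition}
A system is \emph{confined} if all displacements stay within a bounded distance of one rational plane. It \emph{has barriers} if there are a line and a subsegment of $D$ with the following property. Through every point of the subsegment passes a two-sided infinite path whose displacements stay within a bounded distance of the line and tend to its two ends.
\end{definition}

A system in which one reflection is missing is confined, because three marks lie in a rational plane. The same is true if one domain is a single point. Indeed, by rational independence, a path from that point to itself gives either the identity or the symmetry at its mark, so this letter is needed at most once.

We use two operations and their inverses. A \emph{transmission} replaces a reflection $\sigma$ by $\tau\sigma\tau$, provided the domain of $\sigma$ lies in that of $\tau$. A \emph{cut} removes an end piece of $D$ that lies in one domain only and is shorter than half of it, and shrinks that domain symmetrically. After changing a bounded number of letters at its ends, a path in one system gives a path with the same isometry in the other. Hence both properties are preserved. Systems related by these operations are called \emph{equivalent}.

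Our systems have the following shape. One reflection, the \emph{cover}, acts on all of $D$. Two are \emph{anchored}: their domains contain an end of $D$, and a transmission along the cover moves them to the other end. The fourth is \emph{floating}, and the distances from its domain to the ends of $D$ are its \emph{offsets}. The system is \emph{balanced} if the two anchored lengths and the two offsets have the same sum.

Composing the cover with the other three reflections gives three partial translations. If a balanced system has a zero offset, these form a special system in the sense of \cite{AHS2}.

\subsection{The system of an admissible function}
We first check that the functions $A\cos\pi x+B\cos\pi y+C\cos\pi z$ are admissible. Under \eqref{range}, the first neck is bounded by $B\cos\pi y+C\cos\pi z=\kappa$ with $|B-C|<\kappa<B+C$. With $u=B\cos\pi y$, the curvature of this curve has the sign of
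$$\kappa u^2+(C^2-B^2-\kappa^2)u+B^2\kappa .$$
The discriminant $(C^2-(B+\kappa)^2)(C^2-(B-\kappa)^2)$ is negative, so the neck is convex.

Now let $f$ be admissible. Suppose $E$ does not satisfy \eqref{range}. Then the level surface misses one family of parallel coordinate planes, except possibly at the points of one lattice coset. A plane orthogonal to $H$ contains at most one such point, so the components of its section lie in strips. From now on we assume \eqref{range}.

Put $N_0=\{f\ge E\}\cap[-1,1]^3$. The set $\{f\ge E\}$ is the union of the translates $N_0+2n$, $n\in\Z^3$, and two translates meet only along a neck. Decreasing the absolute values of the coordinates keeps a point in $N_0$.

Let $P_i$ be a highest point of $\Sigma_i$; its coordinates are non-negative. For $0\le z\le H\cdot P_i$, let $K_i(z)$ be the component of the section of $N_0$ at height $z$ that contains the convex set $\{0\le \bx\le P_i,\ H\cdot\bx=z\}$.

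Suppose $\bx\in N_0$ has height $z\ge0$ and its positive part satisfies $\bx^+\le P_i$. Then $\bx\in K_i(z)$, because the segment from $\bx$ to the multiple of $\bx^+$ of height $z$ lies in $N_0$. This applies to the diameter of $\Sigma_i$ through $P_i$, and to its translate on the opposite neck $-\Sigma_i$. Sections of a convex neck are connected. Therefore the sections of both $\Sigma_i$ and $-\Sigma_i$ at height $z\ge 0$ lie in $K_i(z)$. Negative heights are described by central symmetry.

Let $\theta_{ij}$ be the largest $z$ with $K_i(z)=K_j(z)$. By scaling, the equality holds at all lower heights. Hence the two smallest $\theta_{ij}$ coincide, and we number the axes so that
$$\theta=\theta_{12}\ \ge\ \theta'=\theta_{13}=\theta_{23}.$$
The $\theta_{ij}$ do not increase with $E$. They are continuous from the right, since shrinking a connecting path towards $0$, and $P_i$ towards $\be_i$, moves them into $\{f>E\}$.

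Put $\theta_1=\theta_2=\theta$ and $\theta_3=\theta'$. Let $\mathcal S(\theta,\theta')$ be the system on $D=[-\theta,\theta]$ with the cover marked by $0$, and with reflections on the possibly empty segments $[2h_i-\theta_i,\theta_i]$ marked by $\be_i$.

\begin{proposition}\label{model}
If $\mathcal S(\theta,\theta')$ is confined, then every component of every section of $\{f=E\}$ lies in a strip. If it has barriers, the same holds for every level below $E$.
\end{proposition}
\begin{proof}
For $z>\theta_i$ the component $K_i(z)$ meets no necks except $\pm\Sigma_i$. Crossing $-\Sigma_i$ leads to a component of the same kind, at relative height $z+2h_i$. So a neck section at a height $z>\theta_i$ leads into a dead end of bounded size. By symmetry, so does one at a height $z<2h_i-\theta_i$.

The other sections of $\Sigma_i$ have heights in $[2h_i-\theta_i,\theta_i]$. They join the components $\pm K_1(|z|)$, $|z|\le\theta$, of adjacent translates of $N_0$. Thus, apart from dead ends, moving in a plane section of $\{f\ge E\}$ amounts to following a path of the system, and the displacement is the centre of the current translate. This gives the first claim.

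If there are barriers, every point of every plane lies between two connected subsets of $\{f\ge E\}$ that run to both ends of two parallel strips. A curve of a lower level cannot cross them.
\end{proof}

The anchored lengths of $\mathcal S(\theta,\theta')$ are $2(\theta-h_1)$ and $2(\theta-h_2)$. The floating length is $2(\theta'-h_3)$, and the offsets are $\theta-\theta'$ and $\theta-\theta'+2h_3$. So the system is balanced exactly when $\theta+\theta'=h_1+h_2+h_3$.

\section{The induction}\label{s3}
\subsection{States and steps}
The induction has five \emph{states}, each with four positive coordinates:
$$
\begin{array}{lll}
\sR(x,m,c,t): & c>x\ \to\ \sR'(x,m,c-x,t), & c<x\ \to\ \sL(x-c,m,c,t);\\[2pt]
\sR'(x,m,b,t): & b>2m\ \to\ \sR(x,m,b-2m,t), & b<2m\ \to\ \text{hole};\\[2pt]
\sL(e,m,c,t): & t>e\ \to\ \sL'(e,m,c,t-e), & t<e\ \to\ \sS(e-t,m,c,t);\\[2pt]
\sL'(e,m,c,g): & g>c\ \to\ \sL(e,m,c,g-c), & g<c\ \to\ \sS(g,m,e,c-g);\\[2pt]
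\sS(g,m,c,t): & \to\ \sR(|g-m|,\min(g,m),c,t). &
\end{array}
$$
It \emph{stops} at a hole or at a tie. Each step subtracts a \emph{loser} (twice, in $\sR'$) from a \emph{winner}. We think of four slots, with the \emph{outcome} of the subtraction staying in the slot of the winner; the table only renames the slots. The old coordinates are non-negative unimodular combinations of the new ones. The sequence of steps made by a point is its \emph{itinerary}.

A \emph{cycle} is the part of an itinerary between two exits from $\sS$. It consists of an $\sR$-\emph{run}, which reduces $c$ modulo $x+2m$, an $\sL$-\emph{run}, which reduces $t$ modulo $e+c=x$, and at most four other steps.

The states stand for the following balanced systems, all with floating length $c$:
$$
\begin{array}{lll}
&\text{anchored lengths}&\text{offsets}\\
\sR(x,m,c,t)& t+m,\ \ t+m+x& t,\ \ t+2m+x\\
\sL(e,m,c,t)& t+m,\ \ e& t,\ \ e+m\\
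\sS(g,m,c,t)& t+m,\ \ t+g& t,\ \ t+g+m .
\end{array}
$$
The states $\sR'$ and $\sL'$ stand for the same systems as the states before them.

\begin{lemma}\label{equiv}
Each step leads to an equivalent system. If $x\le c\le x+2m$ in the state $\sR$, the system is confined. If both inequalities are strict, it also has barriers.
\end{lemma}
\begin{proof}
The step from $\sS$, and the step from $\sL$ with $t<e$, do not change the system. In the other cases put both anchored domains at the left end. Put the floating domain at distance $t$ from that end in the state $\sR$, and at distance $e+m$ in the state $\sL$. Cut $D$ down to the rightmost endpoint of these three domains. Then take as the new cover:
\begin{itemize}
\item for $\sR$ with $c<x$, the longer anchored reflection;
\item for $\sR$ with $c>x+2m$, the floating one, after extending $D$ by $t$ to the right;
\item for $\sL$ with $t>e+c$, the anchored one of length $t+m$;
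\item for $\sL$ with $e<t<e+c$, the same one, after extending $D$ by $e+c-t$ to the left.
\end{itemize}
The resulting lengths are those in the table.

If $x\le c\le x+2m$, the three domains lie in the left half of $D$. Except at its centre, the cover then only attaches a dead end to each point. So the system is confined.

Let the inequalities be strict, and let $J$ be the longer anchored domain. The two anchored reflections connect any two points of $J$ that differ by a multiple of $x$. The floating reflection preserves a subsegment of $J$ of length $\min(c,2m+2x-c)>x$. Hence every point of $J$ can be moved into that subsegment and reflected there. We obtain two reflections defined on the whole circle $\R/x\Z$, and iterating their product gives barriers.
\end{proof}

Let $\rho=(1,0,-1,1)$ in the initial state $\sL$. A linear form is \emph{absolute} if it vanishes on $\rho$, and \emph{relative} if it equals $\pm1$ on $\rho$. By the table, the coordinates $x,m,g$ are always absolute and $b,c,e,t$ are always relative. For $\mathcal S(\theta,\theta')$, the absolute forms are linear forms in $H$. Moving along $\rho$ means increasing $\theta$ and decreasing $\theta'$ by the same amount.

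\begin{theorem}\label{slice}
Let $F$ be a real analytic function on an open subset $U$ of the plane $\{\omega\in\R^3:\omega_1+\omega_2+\omega_3=1\}$. Suppose that the equations
$$e+c=\omega_1,\qquad m=\omega_2,\qquad c+t=\omega_3,\qquad t=F(\omega)$$
define a state $\sL(e,m,c,t)$ for all $\omega\in U$. Then the induction stops for almost every $\omega\in U$.
\end{theorem}

\subsection{Combinatorial properties}
In what follows, either all four slots or three of them are declared \emph{active}. Fix $s>0$ and call a coordinate \emph{small} if it is less than $2s$. A step is \emph{critical} if its outcome is small and is less than twice each active coordinate before the step.

\begin{lemma}\label{comb}
\begin{enumerate}
\item[(a)] Along an infinite itinerary all coordinates tend to zero.
\item[(b)] The number of critical steps made while some coordinate is not small is at most an absolute constant $k_0$.
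\item[(c)] Suppose that the slot $u$ never wins during some stretch of the itinerary. Write the initial coordinate of another slot as $\sum q_jy_j$ in the final coordinates. Then $q_u\le4\sum_{j\neq u}q_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The losers have a finite sum. At the start of a cycle, each of $m,c,t$ is bounded by a loser of the previous cycle, so they tend to zero. While $x>c+t+m$, a cycle only subtracts $c+t+m$ from $x$. So $x$ eventually falls below this sum, and the total, which never increases, tends to zero.

(b) Of two consecutive losers in a run, at least one is active. So a run ends within four steps after a critical one, and a cycle contains boundedly many critical steps. A slot that is small stays small. Consider a cycle in which no new slot becomes small.

If $x$ is not small at its start, then no winner in the cycle is small. Hence there is no critical step, and the next $x$ is not small. If $x$ is small at its start, then so are $c$ and $t$, which are reduced below $x$. Then $m$ is not small, and the next $x$ is not small either. So only boundedly many cycles contain critical steps.

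(c) A step adds to the coefficient of the loser once or twice the coefficient of the winner. The table shows that if two consecutive wins of a slot are over the same slot, then the latter has won in between. Indeed, within a run the winner alternates between two losers. After a win in $\sS$, a slot next defeats $c$. After defeating $c$ in $\sR$ or $t$ in $\sL$, it next defeats $t$ or $m$ respectively, or else a slot that has won meanwhile. The remaining wins are over slots that have won meanwhile or over the other loser of a run.

So each win over $u$, except the last one of each slot, is followed by a win of the same slot over a slot other than $u$. That win adds at least half as much to $\sum_{j\ne u}q_j$. The last wins contribute at most $2\sum_{j\ne u}q_j$.
\end{proof}

\section{Hypersurfaces that avoid the holes}\label{s4}
We say that a set \emph{meets a hole} if the induction ends in a hole at one of its points. Such points form an open set. Hypersurfaces in this section are connected analytic cones in $\R^4_+$. We repeatedly use the following observation.

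\smallskip
\noindent$(*)$\ \emph{Suppose that a path-connected set follows one itinerary up to a state $\sR$. If $c-x$ changes sign on it, or if $c/(x+2m)$ is unbounded on it, then it meets a hole.}
\smallskip

Indeed, the holes in that run are the sets $x<c-n(x+2m)<x+2m$ with $n\ge0$.

\begin{lemma}\label{rel}
A segment parallel to $\rho$, on which no tie occurs in the states $\sL$ and $\sS$, meets a hole. If $m=0$ on the segment and we run the induction formally, then some subsegment follows one itinerary up to a state $\sR$ and crosses $c=x$.
\end{lemma}
\begin{proof}
Relative coordinates vary with slope $\pm1$ along the segment. By Lemma \ref{comb}(a), whose proof also applies when $m=0$, every subsegment is eventually cut by some comparison. The comparisons in $\sL$ and $\sS$ are absolute, so they do not cut it. A cut in $\sR$ or $\sR'$ gives the conclusion.

After a cut in $\sL'$, take the adjacent subsegment on which the new $t$ decreases to $0$. On it, $t<e$ at every later state $\sL$. So $\sL'$ never occurs again, and the next cut is in $\sR$ or $\sR'$.
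\end{proof}

A point is \emph{integral} if all absolute integer forms take integer values at it. Consider a \emph{germ} at an integral point $y^0$. By this we mean a decreasing family of path-connected sets shrinking to $y^0$, on which each comparison is eventually decided in one strict way. Suppose that the itinerary of the germ is infinite.

The values of the coordinates at $y^0$ are non-negative and lie in a fixed discrete set. So from some moment on all losers vanish at $y^0$. Hence the itinerary ends in one of three ways:
\begin{enumerate}
\item[($\alpha$)] an infinite $\sR$-run;
\item[($\beta$)] an infinite $\sL$-run, with $e$ and $c$ vanishing at $y^0$;
\item[($\gamma$)] infinitely many cycles, with $c,t,m$ vanishing at $y^0$ and $x$ not vanishing.
\end{enumerate}
In case ($\alpha$) the germ meets a hole by $(*)$.

\begin{lemma}\label{nonint}
Let $\Pi$ be a hypersurface whose projection along $\rho$ has non-empty interior. If $\Pi$ contains an integral point at which the relative coordinates are not integers, then $\Pi$ meets a hole.
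\end{lemma}
\begin{proof}
Take the germ of an analytic arc in $\Pi$ that starts at this point and on which no non-zero absolute integer form vanishes identically. Relative forms do not vanish at the point. So the germ has an itinerary, and cases ($\beta$) and ($\gamma$) are impossible.
\end{proof}

\begin{proposition}\label{rigid}
If a hypersurface $\Pi$ meets no hole, then some non-empty open subset of $\Pi$ follows one finite itinerary and ends in a tie.
\end{proposition}
\begin{proof}
Suppose not. Then every comparison that occurs on an open subset of $\Pi$ is given by a non-zero function on $\Pi$.

If $\Pi$ is a union of segments parallel to $\rho$, Lemma \ref{rel} applies to one of them and gives a contradiction. Otherwise we may assume that $\Pi$ is the graph of a homogeneous function $\phi$ of the absolute parameters. By Lemma \ref{nonint}, $\phi$ takes integer values at integer points. Its second differences tend to zero at infinity, so they vanish there. Hence $\Pi$ is a piece of a rational hyperplane.

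For germs that contain rays of $\Pi$, case ($\gamma$) also leads to a hole. Along a ray towards $y^0$, put $d=c+t+m$. Then $c/d$ is constant and $x/d\to\infty$. Each cycle subtracts $d$ from $x$. So at some point of the ray we reach a state $\sR$ with $x$ slightly less than $c$, which is in a hole.

Take an integer point of $\Pi$ and a generic ray from it. We must be in case ($\beta$), so along the ray $e/x$ is constant and $t/x\to\infty$. The ray therefore passes through a tie $t=e$ at which all coordinates are positive. Near that point the tie holds on a rational two-dimensional cone $\Gamma\subset\Pi$.

Now take an integer point $y^0\in\Gamma$, a vector $v$ tangent to $\Gamma$ and independent of $y^0$, and a vector $v'$ tangent to $\Pi$ that points to the side $t<e$. Consider the germ
$$y^0+\alpha v+\beta v',\qquad 0<\beta\ll\alpha\ll1 .$$
The coordinate $g=e-t$ vanishes on $\Gamma$. Hence so does $m$ at every state after the next exit from $\sS$.

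Again we must be in case ($\beta$). The coordinate $x=e+c$ does not vanish on $\Gamma$, for otherwise the three independent forms $e,c,m$ would. So $t/x\to\infty$ as we approach $y^0$ along $\Gamma$. We find a point $y^1\in\Gamma$ near $y^0$ at which, after some steps of the $\sL$-run, $t=e$ and $e+c>0$.

If $c(y^1)>0$, approach $y^1$ along a generic ray of $\Pi$ in the sector $0<t<e$. Otherwise $e(y^1)>0$, and we use the sector $e<t<e+c$. Both sectors are non-empty, because $t-e$ is not constant along $\Gamma$. In either case, at the next state $\sR$ the coordinates $x$ and $m$ tend to zero while $c$ does not. By $(*)$, $\Pi$ meets a hole, a contradiction.
\end{proof}

\begin{lemma}\label{face}
Fix a state, a slot $u$, and an open disc $\Delta$ in the face $\{y_u=0,\ y_j>0,\ \sum y_j=1\}$. There is $\eta>0$ such that every analytic graph over $\Delta$ with $0<y_u<\eta$ meets a hole.
\end{lemma}
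\begin{proof}
Suppose that $y_u$ is relative. Then the face projects isomorphically along $\rho$. Choose an integer point of the face whose direction lies in $\Delta$. For small $\eta$, Brouwer's theorem shows that the projection of the cone over the graph covers a neighbourhood of the projection of that point. So the cone contains an integral point with $0<y_u<1$, and Lemma \ref{nonint} applies.

Suppose that $y_u$ is absolute. If it is $x$, a generic point of $\Delta$ is in a hole for all small $x>0$. Otherwise, after at most two steps it is $m$. Apply Lemma \ref{rel} with $m=0$ to a generic segment parallel to $\rho$. For small $\eta$, the path on the graph over the resulting subsegment still crosses $c=x$, and we use $(*)$.
\end{proof}

\section{Balls on an analytic hypersurface}\label{s5}
Fix $F$ as in Theorem \ref{slice}. We regard linear forms as functions on $U$. They belong to the space $V$ spanned by $F$ and the affine functions. A relative integer form is $\pm F$ plus an affine function with integer coefficients.

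If $F$ is not affine, then $\nabla F\notin\Z^2$ almost everywhere. So we may shrink $U$ and assume that the gradient of every relative integer form is constant on $U$ up to a relative error of $1/10$. The centres of all balls below range over a compact subset of $U$.

\subsection{Definition and charts}
A \emph{stage} is a finite itinerary. Its coordinates $y_1,\dots,y_4$ are functions on $U$, and a point follows the stage exactly when they are all positive. The constant function $1=e+m+2c+t$ is a positive combination of them.

Let $\omega$ follow the stage, and let $a_j$ be positive weights. The \emph{ball} of radius $\varepsilon$ at $\omega$ is the connected component of $\omega$ in the set
$$\{|y_j-y_j(\omega)|<\varepsilon a_j,\quad j=1,\dots,4\}.$$
We use two choices of weights.
\begin{itemize}
\item For an \emph{ordinary} ball, $a_j=y_j(\omega)$.
\item For a \emph{raised} ball, the last step has an outcome $u$ with $u(\omega)<s$, where $s$ is at most the winner of that step at $\omega$. We give $u$ the weight $s$ and keep the other weights.
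\end{itemize}
The function $u$ may change sign on a raised ball. On a ball of either kind, every coordinate of every shorter stage varies by a relative amount of at most $2\varepsilon$. For a tangent vector $v$ put $\|v\|_B=\max_j|dy_j(v)|/a_j$. Also put $Y=((y_j-y_j(\omega))/a_j)_j$.

We need the following Bernstein inequality (see \cite{FN,FY}). If $\varphi(\xi,\lambda)$ is holomorphic near $\{0\}\times\Lambda$ with $\Lambda$ compact, there are $r_0$ and $C$ such that
\begin{equation}\label{bern}
\max_{\xi\in\mathbb C,\ |\xi|\le4r}|\varphi(\xi,\lambda)|\le C\max_{-r\le\xi\le r}|\varphi(\xi,\lambda)|\qquad(\lambda\in\Lambda,\ r\le r_0).
\end{equation}
It holds because, by the Noetherian property, finitely many Taylor coefficients in $\xi$ dominate all the others. Applying it to each variable in turn gives the same inequality for small rectangles.

\begin{lemma}\label{chart}
There is $\varepsilon_*>0$ such that every choice of centre and weights as above has an analytic chart $\Phi\colon[-1,1]^2\to U$ with the following properties. All constants are uniform.
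\begin{enumerate}
\item The Jacobian of $\Phi$ is constant up to a bounded factor.
\item The image of $\Phi$ contains the ball of radius $\varepsilon_*$. The ball of radius $\varepsilon\le\varepsilon_*$ contains the image of a square of side $\varepsilon/C$.
\item The maps $Y\circ\Phi$ form a precompact family of analytic maps, and every limit has rank two at a generic point.
\item The functions $u\circ\Phi/\max|u\circ\Phi|$, with $0\ne u\in V$, form a precompact family of analytic functions.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau$ be a relative coordinate of smallest weight $a$, and let $G=|\nabla\tau(\omega)|$. Adding $\pm\tau$ to the other relative coordinates gives, together with the absolute ones, three affine functions $\ell_j$. Let $P=\{v:|d\ell_j(v)|\le a_j\}$. Then $|Y|$ is comparable to the larger of $|\tau-\tau(\omega)|/a$ and the norm of $\omega'-\omega$ with unit ball $P$.

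The polygon $P$ has bounded diameter, because the weights bound the variation of the initial coordinates. It is comparable to a rectangle, whose short side we denote by $w$. Choose coordinates $(\xi_1,\xi_2)$ centred at $\omega$ as follows.
\begin{itemize}
\item If $a\ge Gw$, let $w\xi_1$ and $\xi_2$ be the Euclidean coordinates along the short and the long side.
\item If $a<Gw$, let $\xi_1=(\tau-\tau(\omega))/a$, and let $\xi_2$ be the Euclidean coordinate orthogonal to $\nabla\tau(\omega)$.
\end{itemize}
In both cases $\xi_1$ is a linear function of $Y$ with bounded coefficients, and $|\partial Y/\partial\xi_1|\le C$. The Jacobian is constant up to a bounded factor. Up to rescaling $\xi_1$, these coordinate systems belong to a compact analytic family, so \eqref{bern} applies uniformly to the elements of $V$.

Fix small constants $\varepsilon_2\ll\varepsilon_1$. Let $-l_-$ and $l_+$ be the first points on the axis $\xi_1=0$ at which $|Y|=\varepsilon_1$. By \eqref{bern} and Cauchy's estimate, $l_-$ and $l_+$ are comparable. Let $\Phi$ parametrize the rectangle $|\xi_1|\le\varepsilon_2$, $-l_-\le\xi_2\le l_+$.

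On this rectangle $|Y|$ is bounded, and on its boundary $|Y|$ is bounded below. Together with \eqref{bern}, this gives (2), (4) and the precompactness in (3). A limit map determines $\xi_1$ and is non-constant on $\xi_1=0$, so it has rank two.
\end{proof}

In particular, concentric balls of fixed radii have comparable areas. From now on all radii are less than $\varepsilon_*/100$.

\subsection{Covering}
A family of balls is \emph{lethal} if there is $\kappa>0$ such that, in each ball of the family, the induction stops on a subset of relative area at least $\kappa$.

\begin{lemma}\label{cover}
Let each point of a measurable set $A$ be the centre of a ball of radius $\varepsilon$. Suppose that these balls are all ordinary, or all raised with the same $s$, and that they form a lethal family. Then their union contains a set of area at least $\kappa'|A|$ on which the induction stops. Here $\kappa'>0$ depends only on $\kappa$ and $\varepsilon$.
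\end{lemma}
\begin{proof}
Suppose that $B$ meets $B'$ and that the stage of $B'$ is at least as long. Then the two itineraries agree before the last step of $B$. The bounds on relative variation show that $B'$ lies in the ball concentric with $B$ of radius $20\varepsilon$. For raised balls we also use that $|u|\le2s$ at a common point.

Now choose a maximal disjoint subfamily, taking the stages in order of increasing length. By Lemma \ref{chart}, its total area is at least a constant times $|A|$.
\end{proof}

\begin{lemma}\label{onestep}
For each $\varepsilon$ there is $C$ with the following property. Let $B$ be a raised ball of radius $\varepsilon$ with outcome $u$. Then one of the following holds.
\begin{itemize}
\item The induction stops on a subset of $B$ of area at least $|B|/C$.
\item $B$ contains an ordinary ball $B'$ of radius $1/C$ and area at least $|B|/C$. Its stage differs from that of $B$ at most in the last step, its outcome is $|u|$, and on $B'$
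\begin{equation}\label{loglip}
|du(v)|\le C\,|u|\,\|v\|_B .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
If $u\equiv0$, the induction stops. Otherwise Lemma \ref{chart} gives a square of definite size, mapped into $B$, on which $Y\circ\Phi$ is uniformly bi-Lipschitz and $|u\circ\Phi|$ is comparable to its maximum. Then \eqref{loglip} holds there. If the sign of $u$ on this square means a hole, we are done.

Otherwise, \eqref{loglip} and $|u|\le2s$ show that on this square the norm of the ordinary ball is comparable to $\|\cdot\|_B$. Take $B'$ at the centre of the square.
\end{proof}

\section{Final estimations}\label{s6}
\subsection{The descent}
We use the following procedure twice. Let $B_0$ be an ordinary ball of radius $\varepsilon_0$ on which the active coordinates are at least $s$. Put $\delta_0=1$.

Suppose that $B_k\subset B_0$ is an ordinary ball of radius $\varepsilon_k$ on which the active coordinates are at least $s_k=\delta_ks$. Follow each point of the concentric ball of radius $\varepsilon_k/2$ until the first of the following events. One of them occurs by Lemma \ref{comb}(a).
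\begin{enumerate}
\item The induction stops.
\item A step has an outcome less than $s_k$. We attach to the point the raised ball with weight $s_k$.
\item All coordinates are less than $4s$. We attach the ordinary ball and call it \emph{terminal}.
\end{enumerate}
The attached balls are given radius $\varepsilon_k/10$, so they lie in $B_k$. By Lemma \ref{cover}, the balls $B_k$ are lethal if the attached balls are.

Apply Lemma \ref{onestep} to each raised ball. We shall specify $\delta_{k+1}\le\delta_k/2$. If $|u|\ge s_{k+1}$ on $B'$, we call $B'$ a ball $B_{k+1}$ and repeat. Otherwise $B'$ is \emph{exceptional}, and $|u|<2s_{k+1}$ on it.

Every point of $B_k$ has made $k$ critical steps while some coordinate was at least $2s$. By Lemma \ref{comb}(b), $k\le k_0$. Backward induction on $k$ gives the following conclusion.

\smallskip
\noindent$(**)$\ \emph{If the terminal and the exceptional balls are lethal, then so are the balls $B_0$.}

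\subsection{A length that is forced to be small}
Given a stage and a slot $u$, put
$$\|v\|=\max_j|d\log y_j(v)|,\qquad \osc(v)=\max_{i,j\ne u}|d\log(y_i/y_j)(v)| .$$
An ordinary ball is a $(C_0,\eta)$-\emph{clock ball} if, for some slot $u$ and everywhere on the ball,
$$y_u\le\eta\min_{j\ne u}y_j\qquad\text{and}\qquad \|v\|\le C_0\osc(v)\ \text{ for all }v .$$
The second condition says that the ratios of the other three coordinates parametrize the ball. We call $y_u$ the \emph{clock}.

\begin{proposition}\label{clock}
For all $C_0$ and $\varepsilon$ there is $\eta>0$ such that the $(C_0,\eta)$-clock balls of radius $\varepsilon$ are lethal.
\end{proposition}
\begin{proof}
Declare the three other slots active. Let $s$ be $M$ times the value of the clock at the centre, and let $\eta=1/(2M)$. The large constant $M$ is chosen last.

\emph{The second condition persists.} Consider a later stage at which the active coordinates still exceed $M'y_u$. The clock has not won. By Lemma \ref{comb}(c), its share in each initial active coordinate is at most $4/M'$. So the logarithmic derivative of such a coordinate lies within $8\|v\|_{\rm new}/M'$ of the range of the new active ones. It follows that
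$$\|v\|_{\rm new}\le(C_0+1)\bigl(\osc_{\rm new}(v)+16\|v\|_{\rm new}/M'\bigr).$$
For $M'\ge32(C_0+1)$ we get
\begin{equation}\label{free}
\|v\|_{\rm new}\le C_1\osc_{\rm new}(v),\qquad C_1=2(C_0+1).
\end{equation}

\emph{There are no exceptional balls.} Consider a raised ball $B$ in the descent, with outcome $u'=y_i-\lambda y_j$, where $\lambda\in\{1,2\}$. If $y_j$ is the clock, then $u'\ge s_k/4$ on $B$.

Otherwise take a point of $B'$. By \eqref{free} for the stage before the step, the differentials of the active ratios can be prescribed at will. So there is $v$ with $d\log(y_i/y_j)(v)=s_k/y_i$ and $\|v\|\le2C_1$. Then
$$du'(v)=s_k+u'\,d\log y_j(v),$$
and $\|v\|_B$ is bounded. Now \eqref{loglip} gives $|u'|\ge s_k/C$. This defines $\delta_{k+1}$, independently of $M$. We take $M$ so large that $\delta_{k_0+1}M$ is much larger than $M'$.

\emph{The terminal balls are lethal.} On a terminal ball the active coordinates are comparable to $s$, with constants independent of $M$, and the clock is comparable to $s/M$. By Lemma \ref{chart} and \eqref{free}, the projectivized image of the ball contains a graph of height $O(1/M)$ over a disc in the face $y_u=0$. The radius of the disc, and its distance to the boundary of the face, are bounded below independently of $M$.

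There are finitely many discs such that each disc of this kind contains one of them. Choose $M$ so large that Lemma \ref{face} applies to all of them. For this fixed $M$, every limit of the charts of terminal balls meets a hole. Holes are open, so by Lemma \ref{chart} the terminal balls are lethal. We conclude by $(**)$.
\end{proof}

\begin{lemma}\label{except}
In Lemma \ref{onestep}, suppose that all coordinates before the last step are at least $s/2$ on $B$, and that $|u|\le\eta s$ on $B'$. If $\eta$ is small enough, then $B'$ is a $(C_0,2\eta)$-clock ball, where $C_0$ depends only on $\varepsilon$.
\end{lemma}
\begin{proof}
By \eqref{loglip}, $\|v\|\le C\|v\|_B$ and $|du(v)|\le C\eta s\|v\|_B$ on $B'$. So $\|v\|_B$ is bounded by a constant times the largest logarithmic derivative of the coordinates before the step.

A positive combination of those coordinates equals $1$. Hence their logarithmic derivatives are bounded by their mutual differences. For the two compared coordinates the difference is $O(\eta)\|v\|_B$. Therefore $\|v\|_B\le C\osc(v)$.
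\end{proof}

\subsection{Proof of Theorem \ref{slice}}
\begin{proposition}\label{thick}
For all $\varepsilon,\delta>0$, the ordinary balls of radius $\varepsilon$ with $\min y_j\ge\delta\max y_j$ at the centre are lethal.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of such balls, all in the same state, in which the proportion of stopping points tends to zero. Divide the coordinates by their maximum at the centre, and pass to a limit of the charts. A small part of the limit is an analytic surface in $\R^4_+$. It lies in an affine hyperplane that misses the origin, so the cone over it is a hypersurface $\Pi$.

This hypersurface meets no hole. By Proposition \ref{rigid}, an open part of it follows one finite itinerary and ends in a tie $u=0$.

Consider the corresponding parts of our balls. The induction cannot stop on almost all of such a part at this comparison. So each of them contains a raised ball for this comparison, of fixed radius and definite relative area, with $s$ comparable to the coordinates and $\max|u|/s\to0$. By Lemmas \ref{onestep} and \ref{except} and Proposition \ref{clock}, these raised balls are eventually lethal. This is a contradiction.
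\end{proof}

Now let $B_0$ be any ordinary ball of a fixed radius $\varepsilon$. Run the descent with all four slots active, taking for $s$ the infimum of the coordinates on $B_0$. At step $k$, choose $\delta_{k+1}$ so small that Lemma \ref{except} and Proposition \ref{clock} make the exceptional balls lethal. The terminal balls are lethal by Proposition \ref{thick}. By $(**)$, \emph{all} ordinary balls of radius $\varepsilon$ form a lethal family.

Let $X$ be the set of points with an infinite itinerary in a compact subset of $U$. For each $n$, apply Lemma \ref{cover} to the ordinary balls centred at the points of $X$, for their stages of length $n$. It shows that the set of points that make at least $n$ steps and then stop has area at least $\kappa'|X|$. The constant $\kappa'$ does not depend on $n$, while this area tends to zero as $n\to\infty$. Hence $|X|=0$. \qed

\subsection{Proof of Theorem \ref{main}}
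Fix $H$ and a level $E$ satisfying \eqref{range}, and put $h=h_1+h_2+h_3$. If one of the domains of $\mathcal S(\theta,\theta')$ is empty or a point, the system is confined. So assume that $\theta>h_1,h_2$ and $\theta'>h_3$.

A balanced system $\mathcal S(\theta_*,\theta_*')$ with positive lengths and offsets is a state $\sL$ with $m=|h_2+h_3-h_1|$. Its absolute parameters are an invertible rational linear function of $H$. In particular, no tie occurs in the states $\sL$ and $\sS$. By Lemmas \ref{rel} and \ref{equiv}, every segment of such systems with fixed $H$ contains one that is confined and has barriers.

\emph{Case $\theta+\theta'<h$.} Let $\theta_*'$ range over the non-empty interval from $\theta'$ to $\min(h/2,h-\theta)$, and put $\theta_*=h-\theta_*'$. These balanced systems contain $\mathcal S(\theta,\theta')$, and one of them is confined. So $\mathcal S(\theta,\theta')$ is confined, and Proposition \ref{model} applies.

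\emph{Case $\theta+\theta'>h$.} We find a subsystem with barriers and with $\theta_*<\theta$, $\theta'_*<\theta'$. If $h_3>h_1+h_2$, take $\theta_*=h_1+h_2$ and drop the floating reflection. The translations by $2h_1$ and $-2h_2$ then form a circle rotation, which gives barriers. If $h_3<h_1+h_2$, use the balanced systems with $\theta_*=h-\theta'_*$ and
$$\max(h_3,\,h-\theta)<\theta_*'<\min(\theta',\,h/2,\,h-h_1,\,h-h_2).$$
This interval is non-empty. By right continuity of the $\theta_{ij}$, the subsystem is also present at some level above $E$. Proposition \ref{model} applies again.

\emph{Case $\theta+\theta'=h$.} Both $\theta$ and $\theta'$ are monotone in $E$. So they take the same values at all such levels and are functions of $H$ alone. These functions are definable in the o-minimal structure $\R_{\rm an}$. Hence they are analytic on an open subset of full measure in their domain \cite{vdDM}.

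By Theorem \ref{slice}, for almost every such $H$ either $\theta=\theta'$ or the induction stops. At a hole, or at a tie in $\sR$ or $\sR'$, the system is confined by Lemma \ref{equiv}.

The remaining possibilities are $\theta=\theta'$ and a tie in $\sL'$. Both give a system with a zero offset, that is, with three anchored lengths. These lengths are independent rational linear forms in $H$, and there are countably many possible triples of forms. The induction can be continued with $t=0$. It then subtracts the two smaller lengths from the largest, and reaches a hole when the triangle inequalities hold. So it ends in a hole unless the lengths belong to the Rauzy gasket, which has measure zero \cite{DD,AHS1}.

Thus for almost every $H$, at every level, all components of all sections lie in strips. \qed

\begin{thebibliography}{DHMPS}
\bibitem[AHS1]{AHS1} A.~Avila, P.~Hubert, A.~Skripchenko, \emph{On the Hausdorff dimension of the Rauzy gasket}, Bull. Soc. Math. France 144 (2016).
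\bibitem[AHS2]{AHS2} A.~Avila, P.~Hubert, A.~Skripchenko, \emph{Diffusion for chaotic plane sections of 3-periodic surfaces}, Invent. Math. 206 (2016), 109--146.
\bibitem[DL]{DL} R.~De Leo, \emph{Numerical analysis of the Novikov problem of a normal metal in a strong magnetic field}, SIAM J. Appl. Dyn. Syst. 2 (2003).
\bibitem[DD]{DD} R.~De Leo, I.~Dynnikov, \emph{Geometry of plane sections of the infinite regular skew polyhedron $\{4,6\,|\,4\}$}, Geom. Dedicata 138 (2009).
\bibitem[vdDM]{vdDM} L.~van den Dries, C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem[D1]{D1} I.~Dynnikov, \emph{Semiclassical motion of the electron. A proof of the Novikov conjecture in general position and counterexamples}, Amer. Math. Soc. Transl. Ser. 2, 179 (1997).
\bibitem[D2]{D2} I.~Dynnikov, \emph{Interval identification systems and plane sections of 3-periodic surfaces}, Proc. Steklov Inst. Math. 263 (2008), 65--77.
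\bibitem[DHMPS]{DHMPS} I.~Dynnikov, P.~Hubert, P.~Mercat, O.~Paris-Romaskevich, A.~Skripchenko, preprint on the Novikov gasket.
\bibitem[DMN]{DMN} I.~Dynnikov, A.~Maltsev, S.~P.~Novikov, \emph{Geometry of quasiperiodic functions on the plane}, Russian Math. Surveys 77 (2022), 1061--1085.
\bibitem[DN]{DN} I.~Dynnikov, S.~P.~Novikov, \emph{Topology of quasiperiodic functions on the plane}, Russian Math. Surveys 60 (2005).
\bibitem[FN]{FN} C.~Fefferman, R.~Narasimhan, \emph{A local Bernstein inequality on real algebraic varieties}, Math. Z. 223 (1996).
\bibitem[FY]{FY} J.-P.~Fran\c coise, Y.~Yomdin, \emph{Bernstein inequalities and applications to analytic geometry and differential equations}, J. Funct. Anal. 146 (1997).
\bibitem[K]{K} S.~Kerckhoff, \emph{Simplicial systems for interval exchange maps and measured foliations}, Ergodic Theory Dynam. Systems 5 (1985).
\bibitem[KM]{KM} D.~Kleinbock, G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
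\bibitem[MN]{MN} A.~Maltsev, S.~P.~Novikov, \emph{Dynamical systems, topology, and conductivity in normal metals}, J. Stat. Phys. 115 (2004).
\bibitem[MW]{MW} Y.~Minsky, B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).
\bibitem[N]{N} S.~P.~Novikov, \emph{The Hamiltonian formalism and a many-valued analogue of Morse theory}, Russian Math. Surveys 37 (1982).
\bibitem[S]{S} A.~Skripchenko, \emph{Symmetric interval identification systems of order three}, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem[Z]{Z} A.~Zorich, \emph{A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field}, Russian Math. Surveys 39 (1984).
\end{thebibliography}
\end{document}
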